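\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}

\newcommand{\s}{\mathbf{s}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Es}{\E_{\s}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Quantum toroidal algebras and immanants]{Representations of quantum toroidal algebras of toric Calabi--Yau threefolds and Kazhdan--Lusztig immanants}
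\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $q$-characters of all irreducible modules with rational highest weight over the quantum toroidal algebra of an arbitrary consistent brane tiling, for generic parameters. This includes the quantum toroidal superalgebra of $\gl_{m|n}$ in every parity. Each finite truncation of a $q$-character is an explicit Kazhdan--Lusztig immanant of the path matrix of a planar network. The truncated modules are constructed from Bott--Samelson varieties attached to the network.
\end{abstract}

\maketitle

\section{Introduction}

An affine toric Calabi--Yau threefold is encoded by a bipartite graph on a torus, called a brane tiling. The tiling determines an algebra which acts on BPS states. Its rational version is the quiver Yangian of \cite{LY}, and its trigonometric version is the quiver quantum toroidal algebra of \cite{GLY2}, \cite{NW}, \cite{N1}. For the threefold $xy=z^mw^n$, $m\neq n$, one gets the superalgebra $\Es$ associated in \cite{BM1} with $\gl_{m|n}$ and a parity $\s$, see \cite{NT}. In general, the algebra does not come from a Cartan matrix.

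The modules which are well understood have combinatorial bases. These are the Fock and MacMahon modules of $\Es$ constructed by Bezerra and Mukhin \cite{BM2}, and the crystal representations of \cite{LY}, \cite{GLY1}. However, there is an irreducible module $L(\psi)$ for every tuple $\psi$ of rational functions. When the poles of $\psi$ are in resonance, the Cartan currents can have Jordan blocks, and box counting no longer applies. Negu\c{t} described $L(\psi)$ as a quotient of a shuffle algebra \cite{N2}, see also \cite{NT}. This expresses the weight multiplicities as ranks of residue pairings. We know of no earlier formula for these ranks for a general tiling, or for $\Es$ with $mn\neq0$. The problem is raised in \cite{BM2} already for MacMahon modules with boundaries and prohibited boxes.

In this paper we find the $q$-character of $L(\psi)$ for every $\psi$ and every consistent tiling.

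\medskip

The normalized $q$-character is a power series $\chi_g$ in variables $y_v$. Here $v$ runs over pairs consisting of a color and a spectral parameter, and $g_v$ is the order of $\psi$ at $v$. Fix a finite set $S$ of such pairs, and let $\chi_g^S$ be the part of $\chi_g$ which involves only $y_v$ with $v\in S$. We realize $S$ as a set of faces of a weighted planar network, with $y_v$ the weight of the face $v$. Let $P$ be the path matrix of the network. Our main result, Theorem \ref{main}, says that
\begin{equation}\label{intro}
\chi_g^S=\frac1{\text{monomial}}\ \sum_{w\geq w_\mu}(-1)^{\ell(w)-\ell(w_\mu)}\,\mathsf P_{w_0w,\,w_0w_\mu}(1)\ \prod_{i=1}^N P_{a_i,b_{w(i)}},
\end{equation}
where $\mathsf P$ denotes the Kazhdan--Lusztig polynomials of the symmetric group $S_N$. The permutation $w_\mu$ and the indices $a_i,b_i$ are found from $g$ by maximizing lengths of families of disjoint paths. For $\Es$, the matrix $P$ is a supersymmetric Jacobi--Trudi matrix, see Theorem \ref{super}.

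The sum in \eqref{intro} is a Kazhdan--Lusztig immanant \cite{RS2}, that is, an element of the dual canonical basis \cite{S}. So the irreducible $q$-characters of all these algebras are one and the same basis, written in different coordinates. If $w_\mu=1$, the sum is a determinant and counts disjoint paths, as in crystal melting. If $w_\mu$ avoids the pattern $321$, it counts double dimer configurations by \cite{RS1}, \cite{RS2}.

\medskip

To prove the formula, we place a vector space on each face of the network and require an inclusion across each edge. This gives smooth projective varieties over a flag variety. Changing one subspace by one dimension defines operators which satisfy a local form of the relations of the quantum toroidal algebra. The main step, Theorem \ref{generation}, is that these operators and the Chern classes generate the whole convolution algebra. The decomposition theorem then gives both the irreducible modules and their characters.

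The strategy is that of Ginzburg and Vasserot \cite{GV}, \cite{CG} and of Nakajima \cite{Na} for quantum affine algebras. For the hexagonal tiling the network is a grid, and \eqref{intro} is a form of the known formula for quantum affine $\mathfrak{sl}_n$, see \cite{A}, \cite{CDFL}, and \cite{L} for its $(q,t)$-version. Our proof of generation for the grid adapts the induction of \cite{BLM}. We pass to other networks using the moves of Postnikov \cite{P}. The same moves, and the skew form which we use, are basic for dimer models \cite{GK}. Multiple dimer covers were related to webs in \cite{FLL}, and our varieties are the Bott--Samelson varieties of such webs. The tropical rule for highest weights is the one familiar from the theory of canonical bases in cluster algebras \cite{FG}, \cite{KK}.

As in \cite{BM2}, the parameters of the algebra are generic. We do not treat special parameters. The zeroes and poles of $\psi$ are arbitrary.

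\medskip

In Section \ref{alg sec} we recall the algebras and show that $q$-characters depend only on orders of zeroes and poles. Section \ref{net sec} deals with networks. The convolution algebra is studied in Section \ref{conv sec}, and its irreducible modules in Section \ref{irr sec}. The character formulas are proved in Section \ref{char sec}.

\section{Quantum toroidal algebras}\label{alg sec}

\subsection{Brane tilings}
A {\it brane tiling} is a bipartite graph $\Gamma$ on a two-dimensional torus whose faces are discs. Let $\tilde\Gamma$ be its lift to the plane. A {\it zigzag path} turns maximally left at white vertices and maximally right at black ones. We assume that $\Gamma$ is {\it consistent}: in $\tilde\Gamma$, no zigzag path is closed, none passes an edge twice, and no two of them pass two common edges in the same order. Every convex lattice polygon, and so every affine toric Calabi--Yau threefold, comes from a consistent tiling \cite{IU}.

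The dual quiver has the set $I$ of faces of $\Gamma$ as its vertex set. It has one arrow across each edge, going counterclockwise around the white end. Choose $q_e\in\C^\times$ for all arrows, with product $1$ around each vertex of $\Gamma$. These numbers define a homomorphism from the first homology of the torus to $\C^\times$. We assume that they are {\it generic}, meaning that this homomorphism is injective.

Let $\V=I\times\C^\times$. Draw an arrow $(i,u)\to(j,uq_e)$ for each arrow $e:i\to j$ and each $u$. The result is a disjoint union of copies of the quiver dual to $\tilde\Gamma$. For $v,w\in\V$, set
$$B_{vw}=\#\{v\to w\}-\#\{w\to v\}.$$

\subsection{Highest weight modules}
The quantum toroidal algebra $\E_\Gamma$ is generated by the coefficients of currents $E_i(z)=\sum E_{i,k}z^{-k}$, $F_i(z)=\sum F_{i,k}z^{-k}$ and commuting currents $K_i^\pm(z)$, $i\in I$. We allow arbitrary shifts, that is, arbitrary leading powers of $z$ in $K^\pm_i(z)$. Of the defining relations we need only
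\begin{align}
&K_i^\pm(z)F_j(w)=\varphi_{ij}(z/w)\,F_j(w)K_i^\pm(z),\label{KF}\\
&E_i(z)F_j(w)-\sigma_{ij}F_j(w)E_i(z)=\delta_{ij}\,\delta(z/w)\big(K_i^+(z)-K_i^-(z)\big).\label{EF}
\end{align}
Here $\delta(z)=\sum_{k\in\Z}z^k$, $\sigma_{ij}=\pm1$, and $\varphi_{ij}$ is a rational function, expanded in $z^{\mp1}$. The functions $\phi_{ij}=\sigma_{ij}\varphi_{ij}$ satisfy
\begin{equation}\label{phi}
\phi_{ij}(z)\phi_{ji}(z^{-1})=1,\qquad \phi_{ii}(1)=-1,\qquad \operatorname{ord}_{z=u/u'}\phi_{ij}(z)=B_{(i,u),(j,u')}.
\end{equation}
For example, following \cite{N1}, one takes $\sigma_{ij}=1$ and $\varphi_{ij}(z)=\zeta_{ij}(z)/\zeta_{ji}(z^{-1})$, where $\zeta_{ij}(z)$ is a monomial times $(1-z)^{-\delta_{ij}}\prod_{e:i\to j}(1-q_ez)$. Our results hold for all conventions which satisfy \eqref{phi}.

Let $\psi=(\psi_i(z))_{i\in I}$ be non-zero rational functions. Let $L(\psi)$ be the irreducible $\Z^I$-graded module generated by a vector $|\psi\rangle$ such that $E_i(z)|\psi\rangle=0$ and $K_i^\pm(z)|\psi\rangle=\psi_i(z)|\psi\rangle$, see \cite{BM2}, \cite{N2}. Its {\it $q$-character} is the formal sum of the joint eigenvalues of $(K_i^\pm(z))_{i\in I}$, taken with the dimensions of the generalized eigenspaces in each degree. For $v=(i,u)\in\V$, set
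$$g_v=\operatorname{ord}_{z=u}\psi_i(z).$$

\subsection{Local data}
A {\it local datum} consists of an index set and non-zero Laurent series $\psi_v(x),\phi_{vw}(x)\in\C((x))$ such that
$$\phi_{vw}(x)\phi_{wv}(-x)=1,\qquad \phi_{vv}(0)=-1.$$
We denote the orders of these series by $g_v$ and $B_{vw}$.

Let $\dd=(d_v)$ be non-negative integers with finite sum $d$. Let $\Delta_\dd$ be the direct sum of copies of $\C[[x_1,\dots,x_d]]$ over all sequences $(v_1,\dots,v_d)$ which contain each $v$ exactly $d_v$ times. For $f\in\C[[x]]$, define $E_v(f):\Delta_\dd\to\Delta_{\dd-1_v}$ by
\begin{equation}\label{local E}
E_v(f)\,G=\sum_{c:\ v_c=v}\Res_{x_c}\ f(x_c)\,\psi_v(x_c)\prod_{a<c}\phi_{vv_a}(x_c-x_a)\ G.
\end{equation}
The factors are expanded in non-negative powers of $x_a$, and the $c$-th term belongs to the sequence with $v_c$ omitted. Define $R_\dd\subset\Delta_\dd$ recursively: $R_0=0$, and for $\dd\neq0$ we have $G\in R_\dd$ if and only if $E_v(f)G\in R_{\dd-1_v}$ for all $v,f$. Set $L_\dd=\Delta_\dd/R_\dd$.

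\begin{lem}\label{local lem}
The dimension of $L_\dd$ is finite. It depends only on the integers $g_v$ and $B_{vw}$ with $v,w$ in the support of $\dd$.
\end{lem}
\begin{proof}
The operators \eqref{local E} lower the order of vanishing by a bounded amount. So $R_\dd$ contains all series of large order. In particular, it is closed and has finite codimension.

Let $p_{w,k}$ be multiplication by $\sum_{v_a=w}x_a^k$. Then $[E_v(f),p_{w,k}]=\delta_{vw}E_v(x^kf)$. By induction, $R$ is stable under multiplication by series which are symmetric in the variables of each index. Hence in the definition of $R$ one may allow $f$ to depend symmetrically on the variables $x_a$, $a\neq c$, as well.

Let $\psi',\phi'$ be another datum with the same orders. The units $\rho_{vw}=\phi'_{vw}/\phi_{vw}$ can be written as $\rho_{vw}(x)=\gamma_{vw}(x)/\gamma_{wv}(-x)$ with units $\gamma_{vw}$. Indeed, order the indices, take $\gamma_{vw}=\rho_{vw}$ and $\gamma_{wv}=1$ for $v<w$, and let $\gamma_{vv}$ be the square root of $\rho_{vv}$ with constant term $1$. Let $\Theta$ be multiplication by $\prod_{a<c}\gamma_{v_cv_a}(x_c-x_a)$. Then
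$$E_v(f)\,\Theta=\Theta\,E'_v(f\eta),\qquad \eta=\frac{\psi_v(x_c)}{\psi_v'(x_c)}\prod_{a\neq c}\gamma_{v_av}(x_a-x_c).$$
The series $\eta$ is invertible and symmetric in the above sense. So $\Theta R'=R$ by induction.
\end{proof}

For a fixed matrix $B$, we set
$$\chi_g=\sum_\dd(\dim L_\dd)\prod_v y_v^{d_v}.$$
For a finite set $S$ of indices, the {\it truncation} $\chi_g^S$ is obtained by setting $y_v=0$ for $v\notin S$. It depends only on the restrictions of $g$ and $B$ to $S$.

If $S=\{v\}$, we may take $\psi_v=x^{g_v}$ and $\phi_{vv}=-1$. Then $\bigoplus L_\dd$ is the exterior algebra on the monomials $x^k$, $0\leq k<-g_v$. Thus
\begin{equation}\label{rank one}
\chi_g^{\{v\}}=(1+y_v)^{\max(0,-g_v)}.
\end{equation}

The next lemma is close to the residue description of $q$-characters in \cite{N2}.

\begin{lem}\label{global lem}
The $q$-character of $L(\psi)$ is $\psi\cdot\chi_g$, where $y_{(j,u)}$ stands for the tuple $(\varphi_{ij}(z/u))_{i\in I}$.
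\end{lem}
\begin{proof}
Identify $F_{i_d,k_d}\cdots F_{i_1,k_1}|\psi\rangle$ with $z_1^{k_1}\cdots z_d^{k_d}$. This presents $L(\psi)$ as a quotient of the direct sum $\Delta$ of copies of $\C[z_1^{\pm1},\dots,z_d^{\pm1}]$ over all sequences $(i_1,\dots,i_d)$. By \eqref{KF}, the current $K_i^\pm(z)$ multiplies by $\psi_i(z)\prod_a\varphi_{ii_a}(z/z_a)$. By \eqref{EF}, the operator $E_{i,k}$ sends $G$ to
$$\pm\sum_{c:\ i_c=i}\ \sum\Res\ z_c^k\,\psi_i(z_c)\prod_{a<c}\phi_{ii_a}(z_c/z_a)\ G\ \frac{dz_c}{z_c}.$$
The inner sum is over all poles $z_c\in\C^\times$, and the sign $\prod_{a\neq c}\sigma_{ii_a}$ depends only on $i$ and the degree. By irreducibility, a vector of non-zero degree vanishes in $L(\psi)$ if and only if all its images under the $E_{i,k}$ do.

Consider the local datum on $\V$ given by $\psi_{(i,u)}(x)=\psi_i(ue^x)$ and $\phi_{(i,u),(j,u')}(x)=\phi_{ij}(ue^x/u')$. For a given target $\Delta_\dd$, the operators \eqref{local E} vanish for all but finitely many $v$. So for each $d$ only finitely many $L_\dd$ are non-zero. The substitutions $z_a=u_ae^{x_a}$ define a map $\Delta\to\bigoplus L_\dd$. It is surjective, since a Laurent polynomial can have prescribed jets at finitely many points.

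If each $z_a$, $a\neq c$, is close to $u_a$, the poles in $z_c$ cluster around finitely many points $u$. Summing the residues cluster by cluster, we see that the map takes $E_{i,k}$ to $\pm\sum_uE_{(i,u)}(u^ke^{kx})$. By interpolation again, on each degree these operators span the same space as the $E_{(i,u)}(f)$. By induction on the degree, the map has the same kernel as $\Delta\to L(\psi)$. So $L(\psi)\cong\bigoplus L_\dd$, and the only eigenvalue of $K_i^\pm(z)$ on $L_\dd$ is $\psi_i(z)\prod_a\varphi_{ii_a}(z/u_a)$.
\end{proof}

The same proof, with polynomials and $z_a=u_a+x_a$, applies to shifted quiver Yangians whose signs satisfy the additive form of \eqref{phi}. So our character formulas hold for them too.

\section{Networks}\label{net sec}

\subsection{Paths and flows}
A {\it network} is a connected directed graph in a disc, without directed cycles, with $k$ sources on the left and $l$ sinks on the right. These have degree one and are numbered from the bottom. Every other vertex is a {\it split}, with one incoming and two outgoing edges, or a {\it merge}, with two incoming edges and one outgoing edge. We draw all edges from left to right. This is possible for any order of the vertices compatible with the edges, see \cite{DT}.

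The faces are partially ordered: the face below an edge is smaller than the face above it. An inner face $v$ is bounded by an upper and a lower directed path, denoted by $\partial^+v$ and $\partial^-v$. We regard paths as functions on edges and set $\partial v=\partial^+v-\partial^-v$. From now on, a {\it path} goes from a source to a sink.

A {\it flow} $\omega$ is a sum of paths. Its {\it height} $h_v$ at a face $v$ is the number of these paths which pass below $v$. Adding $\partial v$ to a flow lowers $h_v$ by one and keeps the other heights.

For functions on edges, define
$$(\omega,\omega')=\sum_{\text{splits}}\omega(e_-)\,\omega'(e_+),\qquad \langle\omega,\omega'\rangle=(\omega,\omega')-(\omega',\omega),$$
where $e_-$ and $e_+$ are the lower and the upper outgoing edge. For inner faces $v,w$, set
$$g_v(\omega)=\langle\partial v,\omega\rangle,\qquad B_{vw}=\langle\partial v,\partial w\rangle.$$
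We call $g(\omega)$ the {\it charge} of $\omega$. A split with faces $u<v<w$ contributes
\begin{equation}\label{split}
h_w-h_v\ \text{ to } g_u,\qquad h_u-h_w\ \text{ to } g_v,\qquad h_v-h_u\ \text{ to } g_w.
\end{equation}
So it contributes $1$ to each of $B_{uv},B_{vw},B_{wu}$. Color the splits white and the merges black. Then $B$ counts one arrow across each edge with ends of different colors, going counterclockwise around the white end, as for a tiling.

For a path $p$, the number $-(\partial v,p)$ is the value of $p$ on the first edge of $\partial^+v$, minus the number of times $p$ leaves $\partial^+v$ at an intermediate vertex. The number $(p,\partial v)$ is described in the same way by $\partial^-v$. Hence $(\partial v,\partial v)=-1$ and
\begin{equation}\label{path charge}
g_v(p)=-1\ \text{ if $p$ contains $\partial^+v$ or $\partial^-v$},\qquad g_v(p)\geq0\ \text{ otherwise}.
\end{equation}

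Give each edge a weight $t_e$. Set $t^\omega=\prod t_e^{\omega(e)}$ and $y_v=t^{\partial v}$. The {\it path matrix} has entries $P_{ab}=\sum t^p$, the sum over the paths from source $a$ to sink $b$.

\subsection{Complete networks}
The $k\times l$ {\it grid} has nodes $(a,b)$, $1\leq a\leq k$, $1\leq b\leq l$, ascending edges $(a,b)\to(a+1,b)$ and descending edges $(a,b)\to(a,b-1)$. Source $a$ is attached to $(a,l)$, and sink $b$ to $(k,b)$. Each node is replaced by a merge followed by a split, and bivalent vertices are erased. The face just above the node $(a,b)$ is also denoted by $(a,b)$. It is inner if $a<k$ and $b<l$.

Let $p_{ab}$ be the lowest path from source $a$ to sink $b$. It turns at the node $(a,b)$. For a $k\times l$ matrix $\mu$ of non-negative integers, the flow $\sum\mu_{ab}p_{ab}$ has, by \eqref{split},
\begin{equation}\label{grid charge}
h_{(a,b)}=\sum_{a'\leq a,\ b'\leq b}\mu_{a'b'},\qquad g_{(a,b)}=\mu_{a+1,b+1}-\mu_{ab}.
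\end{equation}

A {\it flip} contracts an edge with ends of the same color and expands the resulting vertex in the other way. It changes neither the order on faces nor the charges. A {\it square move} changes the colors of the vertices of a quadrilateral face $o$ with alternating colors. In a network, the first vertex of $o$ is a split and the last one is a merge, so they are adjacent. Therefore a square move looks as in Figure \ref{square}. On both sides each incoming edge is connected to each outgoing edge, so the result is again a network.

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[->] (0,0)--(4,0); \draw[->] (0,1)--(4,1);
\draw[->] (1,0)--(1.5,1); \draw[->] (2.5,1)--(3,0);
\node at (.5,.5) {$\la$}; \node at (2,.5) {$o$}; \node at (3.5,.5) {$\rho$};
\node at (2,-.35) {$\beta$}; \node at (2,1.35) {$\theta$};
\node at (5,.5) {$\longleftrightarrow$};
\draw[->] (6,0)--(10,0); \draw[->] (6,1)--(10,1);
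\draw[->] (7,1)--(7.5,0); \draw[->] (8.5,0)--(9,1);
\node at (6.5,.5) {$\la$}; \node at (8,.5) {$o$}; \node at (9.5,.5) {$\rho$};
\node at (8,-.35) {$\beta$}; \node at (8,1.35) {$\theta$};
\end{tikzpicture}
\caption{A square move between $\N$ (left) and $\N'$ (right).}\label{square}
\end{figure}

A network is {\it complete} if it is obtained from a grid by flips and square moves.

\begin{lem}\label{embed}
Every finite set $S\subset\V$ can be identified with a set of inner faces of a complete network so that the two matrices $B$ agree on $S$.
\end{lem}
\begin{proof}
Translate the parts of $S$ which lie in different components of $\V$ to distant places of one component. So we may assume that $S$ is a set of faces of $\tilde\Gamma$. Cut out a large disc containing $S$. We get a plabic (planar bicolored) graph without leaves, whose trips are pieces of zigzag paths. By consistency, it has no closed trips, no self-intersecting trips and no bad double crossings. So it is reduced, see \cite[Theorem 13.2]{P}, \cite[Section 7.8]{FWZ}. Its trip permutation has no fixed points, since no zigzag path passes an edge twice.

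Let $L$ be the number of boundary vertices. Lift the trip permutation to an affine permutation $f$ with $i<f(i)<i+L$, and let $k$ be the average of $f(i)-i$. A graph with this trip permutation is reduced if and only if it has $k(L-k)+1-\ell(f)$ faces, see \cite[Sections 7.1, 7.10]{FWZ}. If $f(i)>f(i+1)$, join the boundary edges $i$ and $i+1$ by a new edge. Color its ends white and black so that these two values of $f$ are exchanged. The inequalities for $f$ persist, $\ell(f)$ drops by one, and one face is added. So the graph stays reduced. We end with $f(i)=i+k$.

Now make the graph trivalent by erasing bivalent vertices and expanding the others. None of these steps changes $B$ on $S$. A grid of suitable size is reduced and has the same trip permutation. Two trivalent reduced plabic graphs with the same trip permutation are related by flips and square moves, see \cite[Theorem 13.4]{P}, \cite[Sections 7.1, 7.4]{FWZ}. So our graph underlies a complete network.
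\end{proof}

\subsection{Immanants}
Let $\mu$ be a $k\times l$ matrix of non-negative integers with sum $N$. Let $a_1\leq\dots\leq a_N$ list the rows of $\mu$, each repeated as many times as its sum. Let $b_1\leq\dots\leq b_N$ list the columns in the same way. The permutations $w\in S_N$ such that $\#\{i\,|\,a_i=a,\ b_{w(i)}=b\}=\mu_{ab}$ for all $a,b$ form a double coset of two parabolic subgroups. Let $w_\mu$ be its longest element, and let $w_0$ be the longest element of $S_N$. The {\it Kazhdan--Lusztig immanant} is
$$\Imm_\mu(P)=\sum_{w\geq w_\mu}(-1)^{\ell(w)-\ell(w_\mu)}\,\mathsf P_{w_0w,\,w_0w_\mu}(1)\prod_{i=1}^NP_{a_i,b_{w(i)}}.$$
If $w_\mu$ is replaced by a permutation which is not the longest in its double coset, the terms of this sum cancel in pairs. So the inversion formula \cite[Theorem 3.1]{KL1} gives
\begin{equation}\label{inversion}
\prod_{a,b}P_{ab}^{\kappa_{ab}}=\sum_\mu\mathsf P_{w_\kappa,w_\mu}(1)\,\Imm_\mu(P),
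\end{equation}
where $\mu$ runs over the matrices with the same row and column sums as $\kappa$. This unitriangular system determines the immanants.

\section{Convolution algebras}\label{conv sec}

\subsection{The varieties}\label{var sec}
Fix a complete network. Fix the values of flows on the edges at the sources and sinks, and let $N$ be the total number of paths. Fix a flag of coordinate subspaces $V_1\subset\dots\subset V_k=\C^N$, where $\dim V_a$ is the height of the face above source $a$.

For a flow $\omega$, let $X_\omega$ be the variety of families $U=(U_v)$ of subspaces of $\C^N$, labeled by all faces, such that
$$\dim U_v=h_v,\qquad U_v\subset U_w\ \text{ for } v<w,\qquad U_v=V_a\ \text{ for the face above source } a.$$
Reading the network from left to right, we choose at each split a new subspace between two given ones, while a merge imposes no new condition. So $X_\omega$ is a tower of Grassmann bundles, and its cohomology is generated by the Chern classes of the $U_v$. For an edge $e$, let $U_e$ be the quotient of the subspace above $e$ by the subspace below $e$. In $K$-theory,
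\begin{equation}\label{tangent}
TX_\omega=\sum_{\text{splits}}\Hom(U_{e_-},U_{e_+}).
\end{equation}

The subspaces above the sinks form a flag $W_1\subset\dots\subset W_l$. This defines a map $\pi$ from the finite union $X=\bigsqcup X_\omega$ to a partial flag variety $\Fl$. Set
$$Z=X\times_\Fl X,\qquad \A=H_*(Z,\C).$$
The space $\A$ is an algebra under convolution \cite[Section 2.7]{CG}. It contains $H^*(X)$ as the classes on the diagonal.

Let $T\subset GL_N$ be the diagonal torus, with weights $\ep_1,\dots,\ep_N$. At a fixed point of $T$ in $X$, the faces whose subspaces contain the $i$-th basis vector are the faces above a path $p_i$. So the fixed points of $X_\omega$ are the tuples of paths $\pp=(p_1,\dots,p_N)$ with prescribed sources and with sum $\omega$.

\begin{lem}\label{paving}
The variety $Z$ and the fibers of $\pi$ over fixed points are paved by $T$-stable affine spaces, each containing one fixed point.
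\end{lem}
\begin{proof}
Choose a Borel subgroup which contains $T$ and preserves the $V_a$, and a regular cocharacter which contracts its unipotent radical. The Bia{\l}ynicki-Birula cells of $X$ are stable under the Borel subgroup. Each cell $C$ maps equivariantly onto a Schubert cell, so this map is smooth. Hence the non-empty varieties $C\times_\Fl C'$ and $C\cap\pi^{-1}(W)$, with $W$ a fixed point, are smooth. Each is contracted to a point by the cocharacter, so it is an affine space.
\end{proof}

By a {\it cycle on} a closed subset of $Z$ we mean a linear combination of classes of its subvarieties. By the lemma, $\A$ is spanned by cycles. Convolution is also defined on Chow groups, by refined intersection \cite[Chapters 6, 8, 19]{F}. So the product of cycles on two subsets is a cycle on their composition. All Chow groups are taken with complex coefficients.

\subsection{Hecke operators}
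Let $v$ be an inner face. Let $H_v^d\subset Z$ be the variety of pairs $(U,U')$ which agree at all faces except $v$, with $U_v\subset U_v'$ of codimension $d$. Set $\LL=U_v'/U_v$. We consider one component at a time. It is again a tower of Grassmann bundles, in which both $U_v$ and $U_v'$ are chosen at the first vertex of $v$. Let $e_\pm$ be the first edge of $\partial^\pm v$, and let $D_\pm$ be the set of edges which leave $\partial^\pm v$ at intermediate vertices. Comparison with \eqref{tangent} gives
\begin{equation}\label{relative}
\begin{aligned}
TH_v^d-T_UX&=\Hom\Big(\LL,\ U'_{e_+}-\sum_{e\in D_+}U_e\Big),\\
TH_v^d-T_{U'}X&=\Hom\Big(U_{e_-}-\sum_{e\in D_-}U_e,\ \LL\Big).
\end{aligned}
\end{equation}

For $f\in\C[x]$, consider the class $f(c_1(\LL))\cap[H^1_v]$. Let $E_v(f)\in\A$ be its transpose. Let $F_v(f)\in\A$ be the class itself, multiplied by $(-1)^{(\partial v,\omega)+1}$ on the component with $U\in X_\omega$. Thus $F_v(f)$ lowers $h_v$ and $E_v(f)$ raises it.

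By \eqref{split}, the charge $g_v$ is an integer linear combination of heights. Let $K_v(x)$ be the corresponding product of powers of the Chern polynomials $x^{h_w}-c_1(U_w)x^{h_w-1}+\cdots$, expanded at $x=\infty$. On $X_\omega$ it equals $x^{g_v(\omega)}$ modulo classes of positive degree.

\begin{lem}\label{relations}
Set $\sigma_{vw}=(-1)^{(\partial w,\partial v)}$. In $\A$ we have
\begin{align*}
&K_v(x)\,F_w\big(f(x')\big)=F_w\big((x-x')^{B_{vw}}f(x')\big)\,K_v(x),\\
&E_v(f)F_w(f')-\sigma_{vw}F_w(f')E_v(f)=\delta_{vw}\Res_x\,f(x)f'(x)K_v(x),
\end{align*}
where $(x-x')^{B_{vw}}$ is expanded in $x'$ and $\Res_x$ is the coefficient of $x^{-1}$.
\end{lem}
\begin{proof}
All these classes are $T$-equivariant. By Lemma \ref{paving}, the equivariant homology of $Z$ is free over $\C[\ep_1,\dots,\ep_N]$. So it acts faithfully on $\C(\ep_1,\dots,\ep_N)$-valued functions $\alpha$ on the fixed points of $X$, and it is enough to check the relations there. By \eqref{relative} and the localization formula,
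\begin{align*}
(F_v(f)\alpha)(\pp)&=\sum_{i:\ p_i\supset\partial^+v}f(\ep_i)\prod_{j\neq i}(\ep_i-\ep_j)^{(\partial v,p_j)}\ \alpha(\dots,p_i-\partial v,\dots),\\
(E_v(f)\alpha)(\pp)&=\sum_{i:\ p_i\supset\partial^-v}f(\ep_i)\prod_{j\neq i}(\ep_i-\ep_j)^{-(p_j,\partial v)}\ \alpha(\dots,p_i+\partial v,\dots).
\end{align*}
The series $K_v(x)$ multiplies by $\prod_j(x-\ep_j)^{g_v(p_j)}$. This gives the first relation.

For the second one, consider the terms in which $E_v$ changes $p_i$ and $F_w$ changes $p_j$. If $i\neq j$, the terms in the two products have a common factor, multiplied by $(\ep_j-\ep_i)^{(\partial w,\partial v)}$ and by $(\ep_i-\ep_j)^{(\partial w,\partial v)}$, respectively. So they cancel.

Let $i=j$ and $v\neq w$. Paths correspond to upper sets of faces, and upper sets are closed under union and intersection. So the term is present in both products or in neither, with the same coefficient. If it is present, then $v$ and $w$ are incomparable. Then they have no common vertex, so $\sigma_{vw}=1$ and the terms cancel.

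Finally, let $i=j$ and $v=w$. Since $\sigma_{vv}=-1$, these terms add up to the sum of $f(\ep_i)f'(\ep_i)\prod_{j\neq i}(\ep_i-\ep_j)^{g_v(p_j)}$ over all $i$ such that $p_i$ contains $\partial^+v$ or $\partial^-v$. By \eqref{path charge}, this is the sum of all finite residues of $ff'K_v$.
\end{proof}

Let $\A^\circ\subset\A$ be the subalgebra generated by $H^*(X)$ and all $E_v(f)$, $F_v(f)$. It is stable under transposition.

\begin{thm}\label{generation}
For every complete network, $\A^\circ=\A$.
\end{thm}

Flips change neither $X$ nor $H^d_v$. So the theorem follows from Propositions \ref{grid prop} and \ref{move prop} below. We first prove a lemma used in both.

A {\it chain} is a fiber product over $X$ of a sequence of components of the varieties $H_v^d$ and their transposes. Its points are sequences of points of $X$, and the two ends define a map to $Z$. We call a chain {\it good} if it has the dimension expected of a fiber product, and if choosing its subspaces in a suitable order makes it a tower of Grassmann bundles.

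\begin{lem}\label{chain}
All cycles on $H^d_v$, and all cycles on the image of a good chain, belong to $\A^\circ$.
\end{lem}
\begin{proof}
Let $C$ be a good chain, and suppose that all cycles on its factors are in $\A^\circ$. The refined intersection of the factors is a positive multiple of $[C]$. The Chow ring of $C$ is generated by classes pulled back from the copies of $X$. So the direct image of any cycle on $C$ is in $\A^\circ$. A proper surjective map is surjective on Chow groups, so the same holds for all cycles on the image of $C$.

The chain of $d$ copies of $H^1_v$ is a flag bundle over $H_v^d$. It is good, because each new step changes the dimension by the rank in the second line of \eqref{relative}. This proves the first claim, and then the second one.
\end{proof}

\subsection{The case of the grid}

\begin{prop}\label{grid prop}
For the grid, $\A^\circ=\A$.
\end{prop}
\begin{proof}
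A point of $X$ is a family $U_{ab}$, increasing in both indices, with $U_{al}=V_a$. We set $U_{a0}=U_{0b}=0$. A point $(U,U')\in Z$ gives two flags in each $V_a$. In a basis of $V_a$ adapted to both, we say that a vector has type $(b,c)$ if it first appears in $U_{ab}$ and in $U'_{ac}$. Let $R^a_{bc}$ be the corresponding graded piece of $V_a$, and let $r^a_{bc}$ be its dimension. These numbers define a stratum $Z_r\subset Z$ and $GL(V_a)$-orbits $O_r^a$ of pairs of flags. We consider only non-empty strata.

Let $\tilde Z_r$ be the variety of points of $\prod_aO^a_r$ together with injective maps $V_a\to V_{a+1}$ which respect both flags. It is open in a vector bundle over $\prod_aO_r^a$, and each $O^a_r$ is an iterated affine bundle over a partial flag variety. So $\tilde Z_r$ is smooth and irreducible, and its Chow ring is generated by the Chern classes of the $R^a_{bc}$. It is also a Zariski locally trivial bundle with fiber $Z_r$ over the variety of chains of injective maps. Hence $Z_r$ has the same three properties.

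Set $\|r\|=\sum(b-c)^2r^a_{bc}$. For fixed flows, $\|r\|$ is a constant minus $2\sum\dim(U_{ab}\cap U'_{ac})$. So it strictly decreases when the orbits degenerate. We prove by induction on $\|r\|$ that all cycles on $\overline{Z_r}$ are in $\A^\circ$. If $\|r\|=0$, then $Z_r$ is a component of the diagonal, and this is clear.

Let $\|r\|>0$. After transposing, we may assume that $r^a_{bc}\neq0$ for some $b>c$. Choose such a triple with $c$ minimal, and then, for these $b$ and $c$, with $a$ maximal. The two flags in $V_k$ coincide, so $a<k$ and the face $v=(a,b-1)$ is inner. Let $d=r^a_{bc}$. For $(U,U')\in Z_r$, let $U''$ be obtained from $U$ by replacing $U_v$ with
\begin{equation}\label{enlarge}
U''_v=U_v+(U_{ab}\cap U'_{ac}).
\end{equation}
By our choices, $V_{a+1}$ has no vectors of type $(b,c')$ with $c'\leq c$. So $U''_v\subset U_{a+1,b-1}$, and $U''\in X$. The pair $(U'',U')$ lies in a stratum $Z_{r''}$, where $r''$ is obtained by changing the $d$ vectors of type $(b,c)$ in $V_a$ to type $(b-1,c)$. In particular, $\|r''\|<\|r\|$.

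Let $C$ be the variety of all triples $(U,U'',U')$ with $(U,U'')\in H_v^d$ and $(U'',U')\in\overline{Z_{r''}}$. Let $C^\circ\subset C$ be the open subset where
$$(U'',U')\in Z_{r''},\qquad U_v+(U''_v\cap U'_{ac})=U''_v.$$
On $C^\circ$, the space $U_v\cap U'_{ac'}$ has codimension $d$ in $U''_v\cap U'_{ac'}$ for $c'\geq c$. For $c'<c$ the two spaces coincide, since the latter lies in $U_{a,b-2}$ by the minimality of $c$. So $C^\circ$ maps to $Z_r$.

Consider the flags in $V_a$ alone. The corresponding triples form a Grassmann bundle over the irreducible variety $\overline{O^a_{r''}}$, and by the same computation a dense open part maps to $O^a_r$. So all of them map to $\overline{O^a_r}$. Therefore $C$ maps to the union of $Z_r$ and strata of smaller norm. If a point of $C$ maps to $Z_r$, then $\dim(U''_v\cap U'_{ac})\geq\dim(U_{ab}\cap U'_{ac})$ by semicontinuity, which forces \eqref{enlarge}. Thus $C^\circ$ is the full preimage of $Z_r$, and it maps to $Z_r$ isomorphically.

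We compute its dimension by comparing $\tilde Z_r$ with $\tilde Z_{r''}$. The choice of $U_v$ adds $d\dim(U_v/U_{a,b-2})$ parameters. The only new condition on the maps is the vanishing of the induced map
$$U_{a-1,b-1}/U_{a-1,b-2}\to U''_v/U_v.$$
Its source has a basis of vectors of types $(b-1,c')$, where $c'\geq c$ by the minimality of $c$. A linear map $V_{a-1}\to V_a$ which respects $U''$ and $U'$ can send them to arbitrary vectors of $U''_v\cap U'_{ac}$, and this space maps onto $U''_v/U_v$. So these linear conditions are independent, and
$$\dim Z_r-\dim Z_{r''}=d\dim(U_v/U_{a,b-2})-d\dim(U_{a-1,b-1}/U_{a-1,b-2}).$$
This is the rank in the second line of \eqref{relative}. So $C^\circ$ has the expected dimension.

Let $\xi$ be a polynomial in the Chern classes of $\LL$ on $H_v^d$. Let $\gamma$ be a polynomial in the Chern classes of the graded pieces on $Z_{r''}$, and extend it to a cycle on $\overline{Z_{r''}}$. The convolution of the two is in $\A^\circ$ by Lemma \ref{chain} and the induction hypothesis. It is a cycle on the image of $C$, and its restriction to $Z_r\cong C^\circ$ is a positive multiple of $\xi\gamma$. On $Z_r$ we have $\LL\cong R^a_{bc}$. The piece of type $(b-1,c)$ for $(U'',U')$ is an extension of $R^a_{bc}$ by $R^a_{b-1,c}$, and the remaining pieces are unchanged. So the classes $\xi\gamma$ span the Chow ring of $Z_r$. Hence every cycle on $\overline{Z_r}$ differs from an element of $\A^\circ$ by a cycle on strata of smaller norm.
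\end{proof}

\subsection{The square move}\label{move sec}
Let $\N$ and $\N'$ be as in Figure \ref{square}, with varieties $X$ and $X'$. The conditions on $U_o$ are
$$U_\beta\subset U_o\subset U_\la\cap U_\rho\ \text{ in } X,\qquad U_\la+U_\rho\subset U_o\subset U_\theta\ \text{ in } X'.$$
Consider the pairs $(U,U')\in Z$ which agree at all faces except $o$ and possibly one more face $u$, where one of $U_u,U'_u$ is a hyperplane in the other. We call the cycles on this locus {\it elementary}.

\begin{lem}\label{elementary}
For both networks, all elementary cycles belong to $\A^\circ$.
\end{lem}
\begin{proof}
Passing to annihilators turns a network upside down and exchanges the two pictures. So it is enough to treat $\N$. By transposition, we may assume that $U_u\subset U_u'$. We cover the locus by images of good chains and apply Lemma \ref{chain}. Set $U''_o=U_o+U'_o$. Since $\beta$ is the only face directly below $o$, the projection of $H^d_o$ which keeps the larger subspace is a Grassmann bundle.

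Suppose $u\neq\la,\rho$, or there is no face $u$. Enlarge $U_o$ to $U_o''$, then change $U_u$ to $U'_u$, then shrink $U''_o$ to $U'_o$. The corresponding chain is a product of two Grassmann bundles over $H^1_u$, or over $X$. So it is good.

Suppose $u=\la$ or $u=\rho$. First change $U_u$ to $U'_u$, then enlarge $U_o$ to $U''_o$, then shrink it to $U'_o$. The last step adds a Grassmann bundle, so consider the first two. The tower of $H^d_o$ is obtained from the tower of $X$ by replacing the step ``choose $U'_\rho$ between $U_o$ and $U_\theta$'' with the two steps ``choose $U''_o$ between $U_o$ and $U'_\la$, then choose $U'_\rho$ between $U''_o$ and $U_\theta$''. The same replacement turns the tower of $H_u^1$ into a tower for our chain. Here, if $u=\rho$, we choose $U_\rho$ after $U'_\rho$. So the dimension changes by the same amount in both cases, and the chain is good.
\end{proof}

Fix the heights of all faces except $o$. Let $Y$ be the variety of families of subspaces on these faces, with inclusions across all edges other than the sides of $o$. It is the same for both networks. The corresponding components of $X$ and $X'$ map to $Y$, and $\pi$ factors through $Y$. Let $Y_j\subset Y$ be the non-empty strata defined by $\dim(U_\la\cap U_\rho)=j$, and let $IC(Y_j)$ be the intersection complexes of their closures.

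\begin{lem}\label{summands}
The direct images on $Y$ of the constant sheaves of these components are sums of shifts of the complexes $IC(Y_j)$. For $\N$, the largest $h_o$ for which $IC(Y_j)$ occurs is $j$. For $\N'$, the smallest $h_o$ for which it occurs is $h_\la+h_\rho-j$.
\end{lem}
\begin{proof}
For the stated values of $h_o$, the component is smooth and irreducible, and the preimage of $Y_j$ is open in it and isomorphic to $Y_j$. So $Y_j$ is smooth and irreducible, and $IC(Y_j)$ occurs. Beyond these values, the image misses $Y_j$. Every component is a Grassmann bundle, or is empty, over each $Y_j$. So the cohomology sheaves of its direct image are constant on the strata. The first claim now follows from the decomposition theorem \cite{BBD}.
\end{proof}

\begin{prop}\label{move prop}
The equality $\A^\circ=\A$ holds for $\N$ if and only if it holds for $\N'$.
\end{prop}
\begin{proof}
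Convolution of homology classes of fiber products over $Y$ is composition of morphisms, of all degrees, between the direct images \cite[Theorem 8.6.7]{CG}. By Lemma \ref{summands}, the direct images for $\N$ and $\N'$ have the same simple summands up to shift. Summing over all $Y$, we can therefore write the units of the two algebras as
$$1_\N=\sum_i\xi_i\eta_i,\qquad 1_{\N'}=\sum_j\eta'_j\xi'_j,$$
where $\xi_i,\xi_j'$ are classes on the varieties $X\times_YX'$ and $\eta_i,\eta_j'$ are classes on their transposes. The components of $X\times_YX'$ are towers of Grassmann bundles: choose the two subspaces at $o$, and then $U_\rho$ between them. So all these classes are cycles.

Suppose the equality holds for $\N$, and let $\gamma$ be in the algebra of $\N'$. Then
$$\gamma=\sum_{j,j'}\eta'_j\,(\xi'_j\gamma\eta'_{j'})\,\xi'_{j'}.$$
The element in parentheses is a sum of products of generators for $\N$, which are elementary cycles. Insert $1_\N$ between consecutive factors. We obtain $\gamma$ as a sum of products of elements $\eta\,e\,\xi$, where $e$ is elementary for $\N$ and $\eta,\xi$ are cycles on fiber products over $Y$. Such an element is elementary for $\N'$, and Lemma \ref{elementary} applies. The converse is proved in the same way.
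\end{proof}

\section{Irreducible modules}\label{irr sec}

\subsection{The construction}
The orbits $O_\mu$ in $\Fl$ of the stabilizer of the flag $V$ are labeled by the matrices $\mu$ with the given row and column sums. On $O_\mu$ we have $\dim(V_a\cap W_b)=\sum_{a'\leq a,\,b'\leq b}\mu_{a'b'}$. The stabilizers of points are connected. So the decomposition theorem gives
\begin{equation}\label{decomposition}
\pi_*\C_{X_\omega}=\bigoplus_\mu M_{\mu,\omega}\otimes IC(O_\mu)
\end{equation}
with graded vector spaces $M_{\mu,\omega}$. Set $M_\mu=\bigoplus_\omega M_{\mu,\omega}$. If $M_\mu\neq0$, then it is an irreducible $\A$-module \cite[Theorem 8.6.12]{CG}.

\begin{lem}\label{character}
We have $\sum_\omega(\dim M_{\mu,\omega})\,t^\omega=\Imm_\mu(P)$.
\end{lem}
\begin{proof}
Let $W\in O_\kappa$ be a fixed point of $T$. The fixed points in $\pi^{-1}(W)$ are the tuples of paths with prescribed sources and sinks, with $\kappa_{ab}$ paths going from $a$ to $b$. By Lemma \ref{paving},
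$$\sum_\omega\dim H^*(X_\omega\cap\pi^{-1}(W))\ t^\omega=\prod_{a,b}P_{ab}^{\kappa_{ab}}.$$
The stalk of $IC(O_\mu)$ at $W$ has total dimension $\mathsf P_{w_\kappa,w_\mu}(1)$, see \cite{KL2}. Now take stalks in \eqref{decomposition} and compare with \eqref{inversion}.
\end{proof}

\begin{thm}\label{module}
Suppose $M_\mu\neq0$. There is a unique flow $\omega_\mu$ such that
$$\Imm_\mu(P)=t^{\omega_\mu}\,\chi_{g(\omega_\mu)},$$
where $\chi$ is defined by the matrix $B$ of the inner faces of the network.
\end{thm}
\begin{proof}
The algebra $H^*(X)$ is generated by the idempotents of the components and by the power sums $p_k(U_w)$ of Chern roots. We have
$$[p_k(U_w),E_v(f)]=\delta_{vw}E_v(x^kf),\qquad [p_k(U_w),F_v(f)]=-\delta_{vw}F_v(x^kf).$$
Call a vector singular if it is killed by all $E_v(f)$. The space of singular vectors is stable under $H^*(X)$. It is non-zero, since the heights are bounded.

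Suppose $M_{\mu,\omega}$ contains a non-zero singular vector. Classes of positive degree commute and are nilpotent, so it contains a non-zero singular vector $\xi$ killed by all of them. By the relations above and Lemma \ref{relations}, the span of the vectors $F_{v_d}(f_d)\cdots F_{v_1}(f_1)\xi$ is stable under $\A^\circ$. By Theorem \ref{generation}, it equals $M_\mu$. So $M_{\mu,\omega}=\C\xi$, and all other flows in $M_\mu$ have the form $\omega+\sum d_v\partial v$ with $d_v\geq0$. This determines $\omega=\omega_\mu$, and shows that all singular vectors are multiples of $\xi$.

Consider the series $\psi_v=x^{g_v(\omega_\mu)}$ and $\phi_{vw}=\sigma_{vw}x^{B_{vw}}$. They form a local datum, because $\sigma_{vw}\sigma_{wv}=(-1)^{B_{vw}}$ and $\sigma_{vv}=-1$. Send the monomial $x_1^{k_1}\cdots x_d^{k_d}$ of the sequence $(v_1,\dots,v_d)$ to $F_{v_d}(x^{k_d})\cdots F_{v_1}(x^{k_1})\xi$. Since $F_v(x^k)=0$ for large $k$, this defines a surjective map $\bigoplus\Delta_\dd\to M_\mu$. By Lemma \ref{relations}, it intertwines \eqref{local E} with $E_v(f)$, up to a sign which depends only on $v$ and $\dd$. As $M_\mu$ has no singular vectors of non-zero degree, the kernel is $\bigoplus R_\dd$, by induction. So $L_\dd\cong M_{\mu,\,\omega_\mu+\sum d_v\partial v}$, and Lemma \ref{character} finishes the proof.
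\end{proof}

\subsection{Highest weights}

\begin{prop}\label{weights}
For every complete network and every $\mu$, we have $M_\mu\neq0$. For the grid, the charge $g(\omega_\mu)$ is given by \eqref{grid charge}. The charges $g$ and $g'$ of $\omega_\mu$ for the networks $\N$ and $\N'$ of Figure \ref{square} are related by
\begin{equation}\label{tropical}
g'_o=-g_o,\qquad g'_u=g_u+\max(0,g_o)\ \ (u=\beta,\theta),\qquad g'_u=g_u+\min(0,g_o)\ \ (u=\la,\rho),
\end{equation}
and $g'_u=g_u$ for the other faces. Only inner faces are considered here.
\end{prop}
\begin{proof}
For the grid, $U_{ab}\subset V_a\cap W_b$. So a flow whose variety has a point over $O_\mu$ has heights at most \eqref{grid charge}. The variety with exactly these heights maps birationally onto $\overline{O_\mu}$. Hence $M_\mu\neq0$ and $\omega_\mu=\sum\mu_{ab}p_{ab}$.

Consider a square move. For each $Y$ as in Section \ref{move sec}, let $J(Y)$ be the set of $j$ such that $IC(O_\mu)$ occurs in the direct image of $IC(Y_j)$ on $\Fl$. By Lemma \ref{summands}, for either network the heights of $Y$ occur in $M_\mu$ if and only if $J(Y)\neq\emptyset$. So the two modules are non-zero simultaneously, and their highest flows have the same heights $h_u$ for $u\neq o$.

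Take the variety $Y$ with these heights. Let $h_o$ and $h'_o$ be the remaining heights of the two highest flows. By Lemma \ref{summands}, we have $h_o=\max J(Y)$. By the same lemma, the smallest height of $o$ which occurs over $Y$ in the module for $\N'$ is $h_\la+h_\rho-h_o$. By Theorem \ref{module} and \eqref{rank one}, this smallest height equals $h_o'-\max(0,-g'_o)$. Formula \eqref{split} gives $g_o=-g'_o=h_\beta+h_\theta-h_\la-h_\rho$. Therefore
$$h_o+h'_o=\max(h_\la+h_\rho,\ h_\beta+h_\theta).$$
The splits on the square have faces $(\beta,o,\la)$, $(o,\rho,\theta)$ in $\N$ and $(\la,o,\theta)$, $(\beta,\rho,o)$ in $\N'$. So by \eqref{split}, the difference $g'_u-g_u$ equals $h_o+h'_o-h_\la-h_\rho$ for $u=\beta,\theta$, and $h_\beta+h_\theta-h_o-h'_o$ for $u=\la,\rho$. This is \eqref{tropical}.
\end{proof}

\section{Characters}\label{char sec}

\subsection{The general formula}
Let $\psi$ be a highest weight with orders $g_v$, and let $S\subset\V$ be a finite set. Realize $S$ in a complete network as in Lemma \ref{embed}. Choose integer {\it lengths} $\nu_e$ of the edges such that
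$$\text{length}(\partial^+v)-\text{length}(\partial^-v)=g_v\qquad(v\in S).$$
This is possible, since the $\partial v$ form a basis of the integer cycles of the graph.

For $1\leq a\leq k$, $1\leq b\leq l$ and $d=\min(k-a,l-b)$, let $\tau_{ab}$ be the largest total length of a family of disjoint paths from the sources $a,\dots,a+d$ to the sinks $b,\dots,b+d$. Such families exist by the proof below. Set $\tau_{ab}=0$ if $a>k$ or $b>l$. Define
\begin{equation}\label{mu}
\mu_{ab}=\tau_{ab}+\tau_{a+1,b+1}-\tau_{a+1,b}-\tau_{a,b+1}+c_{b-a},
\end{equation}
where the $c_j$ are any integers which make all entries non-negative.

\begin{thm}\label{main}
Let $\Gamma$ be a consistent brane tiling with generic parameters. For every $\psi$, the $q$-character of the $\E_\Gamma$-module $L(\psi)$ is $\psi\cdot\chi_g$, and for every finite set $S$,
$$\chi_g^S=\big(t^{-\omega}\Imm_\mu(P)\big)\Big|_{y_v=0,\ v\notin S}.$$
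Here $\mu$ is given by \eqref{mu}, and $t^\omega$ is the unique monomial for which $t^{-\omega}\Imm_\mu(P)$ is a polynomial in the $y_v$ with constant term $1$.
\end{thm}
\begin{proof}
By Lemmas \ref{local lem}, \ref{global lem}, Theorem \ref{module} and Proposition \ref{weights}, it remains to show that $g_v(\omega_\mu)=g_v$ for $v\in S$. Specialize $t_e=z^{\nu_e}$, and let $\deg$ denote the order of growth at $z=\infty$. We prove that $g_v(\omega_\mu)=\deg y_v$ for all inner faces.

We carry the weights along a sequence of moves to the grid, keeping $P$ fixed. Rescaling the weights at an inner vertex does not change the weights of paths. So for a flip we may assume that the contracted edge has weight $1$, and nothing changes. For a square move we may assume that the lower side of $o$ in $\N$ has weight $y_o^{-1}$ and the other sides have weight $1$. In $\N'$, give the upper side weight $y_o^{-1}$ and the other sides weight $1$. Multiply the weight of the lower incoming edge by $1+y_o^{-1}$, and divide the weight of the upper outgoing edge by the same factor. This invertible operation preserves $P$, and
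$$y'_o=y_o^{-1},\qquad y'_u=y_u(1+y_o)\ \ (u=\beta,\theta),\qquad y'_u=y_u(1+y_o^{-1})^{-1}\ \ (u=\la,\rho).$$
All weights remain subtraction-free functions of $z$. So the numbers $\deg y_v$ change by the invertible rule \eqref{tropical}. Hence it is enough to prove the claim for the grid.

Let $D_{ab}$ be the minor of $P$ with rows $a,\dots,a+d$ and columns $b,\dots,b+d$. By the Lindstr\"om--Gessel--Viennot lemma, in each of our networks it is the sum of the weights of the disjoint families. In the grid there is exactly one such family, namely $p_{ab},p_{a+1,b+1},\dots$. So such families exist in the original network, $\tau_{ab}=\deg D_{ab}$, and $\deg t^{p_{ab}}=\tau_{ab}-\tau_{a+1,b+1}$. For the face $v=(a,b)$ we have
$$\partial v=p_{a+1,b}+p_{a,b+1}-p_{ab}-p_{a+1,b+1}.$$
Therefore $\deg y_v=\mu_{a+1,b+1}-\mu_{ab}$, which is $g_v(\omega_\mu)$ by Proposition \ref{weights}.
\end{proof}

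\subsection{The case of $\Es$}
For the superalgebra $\Es$ no choice of network is needed. We use the notation of \cite{BM2}. Thus $m\neq n$, $m+n\geq3$, the parity $\s=(s_j)_{j\in\Z}$ has period $m+n$, and $\bar j=s_1+\dots+s_j$. The parameters $q_1q_2q_3=1$ are generic. After rescaling the $E_i(z)$, the relations \eqref{KF}, \eqref{EF} hold with $\sigma_{ij}=(-1)^{|i||j|}$ and
$$\varphi_{ij}(z)=\frac{d^{M^\s_{ij}}q^{-A^\s_{ij}}z-1}{d^{M^\s_{ij}}z-q^{-A^\s_{ij}}}.$$
The first two conditions in \eqref{phi} hold, and we take the third one as the definition of $B$.

Fix $u\in\C^\times$ and set
$$v_{j,i}=\big(j\bmod(m+n),\ uq_3^{\bar j}q_2^{-i}\big)\in\V\qquad(j,i\in\Z).$$
These points are distinct and form a component of $\V$. For $w=v_{j,i}$, we have $B_{vw}=-1$ for
\begin{equation}\label{Es quiver}
v=v_{j-1,i},\qquad v=v_{j+1,\,i-s_{j+1}},\qquad\text{and, if } s_j=s_{j+1},\quad v=v_{j,\,i+s_j}.
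\end{equation}
There are no other negative entries.

Fix $k\geq2$. Let $J_1=\{1,\dots,k-1\}$. Let $J_{j+1}$ be obtained from $J_j$ by removing the largest element if $s_j=1$, and the smallest element if $s_j=-1$. Set
$$S_k=\{v_{j,i}\ |\ j\geq1,\ i\in J_{j+1}\}.$$
Every finite subset of a component of $\V$ lies in $S_k$ for suitable $u$ and $k$. Several components are treated by translation, as in Lemma \ref{embed}.

Introduce variables $t_{j,i}$, $i\in J_j$, and set $y_{v_{j,i}}=t_{j,i}/t_{j+1,i}$. Let $P^\s$ be the upper unitriangular $k\times k$ matrix with entries
$$P^\s_{ab}=\sum t_{j_a,a}\,t_{j_{a+1},a+1}\cdots t_{j_{b-1},b-1}\qquad(a<b).$$
The sum is over the one-row supertableaux $j_a\leq\dots\leq j_{b-1}$ such that $i\in J_{j_i}$, where an entry $j$ may be repeated only if $s_j=1$.

Choose integers $\nu_{j,i}$ with $\nu_{j,i}-\nu_{j+1,i}=g_{v_{j,i}}$. For $a\leq b$, let $\tau_{ab}$ be the degree in $z$ of the minor of $P^\s$ with columns $b,\dots,k$ and consecutive rows starting at $a$, evaluated at $t_{j,i}=z^{\nu_{j,i}}$. Define $\mu_{ab}$ by \eqref{mu} for $a<b$, and set $\mu_{ab}=0$ for $a\geq b$.

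\begin{thm}\label{super}
For every highest weight $\psi$, the truncation $\chi_g^{S_k}$ of the normalized $q$-character of the $\Es$-module $L(\psi)$ equals $\Imm_\mu(P^\s)$ divided by a monomial.
\end{thm}
\begin{proof}
Write the sets $J_1,J_2,\dots$ one after another, listing $J_j$ in increasing order if $s_j=1$ and in decreasing order if $s_j=-1$. This is a reduced word for the longest permutation of $k$ letters. Draw $k$ horizontal lines of weight $1$. For the letter $i$ of $J_j$, draw a rung of weight $t_{j,i}$ from line $i$ up to line $i+1$. The path matrix of this network is $P^\s$.

Label by $v_{j,i}$ the face between the rungs $t_{j,i}$ and $t_{j+1,i}$. An edge from a split to a merge gives $B_{vw}=-1$ with $v$ above it and $w$ below it. An edge from a merge to a split gives the opposite. The rungs give the first entry in \eqref{Es quiver}. The horizontal edges between two letters of the same $J_j$ give the second one. The horizontal edges between a letter of $J_j$ and a letter of $J_{j+1}$ have ends of different colors exactly when $s_j=s_{j+1}$, and they give the third one. So the matrices $B$ agree on $S_k$.

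Draw the $k\times k$ grid with the paths $p_{aa}$ as horizontal lines. It consists of the above network for $\s\equiv1$, whose inner faces are the $(a,b)$ with $a<b<k$, followed by descending rungs. A braid move is a composition of flips and one square move. So, after adding the same descending rungs, our network is complete. It is reached from the grid by square moves at inner faces of the ascending part only.

By \eqref{grid charge} and \eqref{tropical}, the charges of $\omega_\mu$ on $S_k$ depend only on the entries $\mu_{ab}$ with $a<b$. These entries involve only the minors $D_{ab}$ with $a\leq b$. Such minors do not change when $P^\s$ is multiplied on the right by a lower unitriangular matrix. So the charges equal $g$, by the proof of Theorem \ref{main}.

Since $\mu$ is upper triangular, the flow $\omega_\mu$ vanishes on the descending rungs of the grid. The moves do not change the heights next to these rungs, so the same holds in our network. A flow $\omega_\mu+\sum d_v\partial v$ vanishes on all descending rungs if and only if $d_v=0$ for $v\notin S_k$. Thus the truncation in Theorem \ref{module} amounts to setting the weights of the descending rungs to zero, which turns the path matrix into $P^\s$.
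\end{proof}

For example, let $k=4$, $s_1=1$, $s_2=-1$. Then $S_4=\{v_{1,1},v_{1,2},v_{2,2}\}$. Suppose $\psi$ has a simple pole at $v_{1,1}$ and order zero at the other two points. Take $\nu_{1,1}=-1$ and all other lengths zero. With $c_1=c_2=0$ and $c_3=1$, the only non-zero entry of $\mu$ is $\mu_{13}=1$. We get
$$\Imm_\mu(P^\s)=P^\s_{13}=t_{2,1}t_{3,2}\big(1+y_{v_{1,1}}+y_{v_{1,1}}y_{v_{2,2}}+y_{v_{1,1}}y_{v_{2,2}}y_{v_{1,2}}\big).$$

\end{document}
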